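\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ol}[1]{\overline{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Traveling waves for half-wave equation]{Uniqueness, nondegeneracy and stability of traveling waves of every speed for the mass-critical half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $L^2$-critical focusing half-wave equation on the line has ground state traveling waves of every speed $|v|<1$. Their masses fill the whole range below the blow-up threshold. Frank and Lenzmann proved uniqueness and nondegeneracy at $v=0$, and perturbative results are available for $|v|$ near $0$ or $1$. We prove uniqueness and nondegeneracy for every speed. As a consequence, each ground state with $v\neq0$ is orbitally stable in the energy space. For $v\neq0$ the profile is complex-valued and the linearized operator is a coupled nonlocal system, so the known oscillation theorems do not apply. We replace them by an exact formula for the linearized energy of a kernel element divided by one of its zeros, combined with a maximum principle for the Jacobian of a planar harmonic map.
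\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
The subject of this paper is the equation
\begin{equation}\label{HW}\tag{HW}
 i\partial_tu=Du-|u|^2u,\qquad u:I\times\R\to\C,
\end{equation}
where $D$ is the Fourier multiplier $|\xi|$. Its flow commutes with translations, phase rotations and the scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$. It preserves
\[
 M(u)=\int|u|^2,\qquad P(u)=-\int i\nabla u\,\ol u,\qquad
 E(u)=\frac12\int|D^{1/2}u|^2-\frac14\int|u|^4 .
\]
Let $Q_0$ be the positive even ground state of $DQ_0+Q_0=Q_0^3$. Solutions with $M(u)<M(Q_0)$ are global, and blow-up occurs at and above this mass \cite{KLR,KKP1,Park}.

Subthreshold solutions need not disperse. The function $e^{it}Q(x-vt)$ solves \eqref{HW} if and only if
\begin{equation}\label{cubic}
 D_vQ+Q-|Q|^2Q=0,\qquad D_v\coloneqq D+iv\nabla .
\end{equation}
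For $|v|<1$, a \emph{ground state with speed $v$} is a nonzero solution of \eqref{cubic} that minimizes
\[
 \frac{\int\ol u\,(D_v+1)u}{\norm{u}_{L^4}^2}\qquad\text{over }H^{1/2}(\R)\setminus\{0\}.
\]
Up to scaling and constant multiples, ground states are the optimizers of the Gagliardo--Nirenberg inequality for $D_v$. Krieger, Lenzmann and Rapha\"el \cite{KLR} showed that they exist for all $|v|<1$, and that their mass decreases from $M(Q_0)$ to $0$ as $|v|$ increases to $1$.

These waves are the basic nonlinear objects below the threshold. Modulation analysis around them requires two facts. The ground state should be unique up to symmetries, and its linearized operator should have no kernel beyond the symmetries. Since \eqref{HW} has no Galilean or Lorentz invariance, each speed is a separate problem.

\subsection{Main result}
For a solution $Q$ of \eqref{cubic}, the linearized operator is the $\R$-linear map
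\[
 L_Qh\coloneqq D_vh+h-|Q|^2h-2\Re(\ol Qh)Q .
\]

\begin{theorem}[Uniqueness and nondegeneracy]\label{main1}
For every $v\in(-1,1)$ there is $Q_v\in H^2(\R)$ such that the ground states with speed $v$ are exactly the functions
\[
 e^{i\gamma}Q_v(\cdot-y),\qquad(\gamma,y)\in\R^2 .
\]
Moreover,
\[
 \ker L_{Q_v}=\operatorname{span}_\R\{iQ_v,\nabla Q_v\}.
\]
The profile satisfies $Q_v(-x)=\ol{Q_v(x)}$ and $Q_v(0)>0$. Its modulus is positive and strictly decreasing in $|x|$. The map $v\mapsto Q_v$ is $C^1$ from $(-1,1)$ to $H^1(\R)$.
\end{theorem}

This has the following dynamical consequence.

\begin{theorem}[Stability at every nonzero speed]\label{main2}
Let $0<|v|<1$.
\begin{enumerate}
\item If $u\in H^{1/2}$ and $M(u)=M(Q_v)$, then $E(u)\ge\frac12|vP(u)|$. Equality holds if and only if $u$ equals $Q_v$ or $Q_{-v}$ up to phase, translation and scaling.
\item There are $\delta_v,C_v>0$ such that, if $\norm{u_0-Q_v}_{H^{1/2}}\le\delta_v$, the solution of \eqref{HW} with data $u_0$ is global and
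\[
 \sup_{t\in\R}\ \inf_{\gamma,y\in\R}\norm{u(t)-e^{i\gamma}Q_v(\cdot-y)}_{H^{1/2}}\le C_v\norm{u_0-Q_v}_{H^{1/2}} .
\]
\end{enumerate}
\end{theorem}

The inequality in (1) restates the sharp inequality of \cite{KLR}; the equality case is new.

\begin{remark}[The subthreshold picture]
For each mass in $(0,M(Q_0))$ and each nonzero momentum, there is exactly one minimizer of the energy up to phase and translation, and it is stable. The restriction $v\ne0$ is necessary. Indeed, $(1+\delta)Q_0$ is even and has negative energy, so it blows up for small $\delta>0$ by Park's theorem \cite{Park}. Thus $Q_0$ is the only unstable ground state.
\end{remark}

Theorem~\ref{main1} follows from a classification that uses only the Morse index and holds for all powers. For $p>1$ consider
\begin{equation}\label{Qeq}
 D_vQ+Q-|Q|^{p-1}Q=0 .
\end{equation}
We call $Q$ \emph{symmetric} if $Q(-x)=\ol{Q(x)}$. The linearized operator and its Morse index are defined in Section~\ref{sec:prelim}. Let $\calG_v$ be the set of symmetric solutions $Q\in H^{1/2}$ of \eqref{Qeq} with Morse index one and $Q(0)>0$.

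\begin{theorem}[General powers]\label{main3}
For every $p>1$ and $|v|<1$, the set $\calG_v$ consists of one function $Q_v$. It has all the properties listed in Theorem~\ref{main1} after the description of the ground states. If $p$ is an odd integer, it is the unique ground state of \eqref{Qeq} up to phase and translation.
\end{theorem}

\subsection{Previous results}
At $v=0$ the profile is real and positive. Amick and Toland \cite{AT} proved uniqueness for $p=2$. Frank and Lenzmann \cite{FL} proved uniqueness and nondegeneracy for general powers and fractional Laplacians on the line. Frank, Lenzmann and Silvestre \cite{FLS} treated all dimensions. The implicit function theorem extends these conclusions to small $|v|$.

At the other end, the cubic ground states converge after rescaling to the traveling wave of the Szeg\H{o} equation, classified by Pocovnicu \cite{Poc}. G\'erard, Lenzmann, Pocovnicu and Rapha\"el \cite{GLPR} used this limit to obtain local uniqueness and invertibility of the linearized operator for $|v|$ close to $1$. Their turbulent two-soliton solution is built on these facts.

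For arbitrary speeds, existence is proved in \cite{KLR,BGLV}. Bugiera, Lenzmann, Schikorra and Sok \cite{BLSS} studied the symmetry of ground states by rearrangement in Fourier space. To our knowledge, uniqueness, nondegeneracy and the stability of an individual wave were open outside the two perturbative ranges.

The blow-up theory is organized around the member $v=0$ of the family. Minimal mass blow-up was constructed in \cite{KLR}. Kim, Kwon and Park \cite{KKP1} constructed unstable Bourgain--Wang type solutions above the threshold. For even data of negative energy and mass near $M(Q_0)$, finite-time blow-up and a log-log upper bound are proved in \cite{Park,KKP2}. In \cite{KKP1} the traveling waves are singled out as a main difference from NLS. They also enter the blow-up profile there: the corrector $iG_1$, defined by $L_{Q_0}[iG_1]=-i\nabla Q_0$, is the tangent $\partial_vQ_v|_{v=0}$ to the curve in Theorem~\ref{main1}.

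\subsection{Discussions on main results}
\ \vspace{5bp}

\emph{1. Method and novelties.}
We follow the plan of \cite{FL}: prove nondegeneracy for every solution of Morse index one, then continue in a parameter to a case where uniqueness is known. Our parameter is the speed.

The nondegeneracy proof is the new part. In \cite{FL}, a nodal domain argument shows that a hypothetical even kernel element changes sign once on the half-line. For $v\neq0$, kernel elements are complex-valued and have no nodal domains. We show instead that a certain \emph{primitive} has constant sign, which is enough.

Two ideas behind this come from elsewhere. Commutators of the Szeg\H{o} projection with rational functions have finite rank, a fact central to the Szeg\H{o} equation \cite{GG,Poc}. Passing from the sign of a Jacobian on the boundary to its sign in the interior is familiar for planar harmonic maps \cite{AN}. Given Theorem~\ref{main1}, stability follows by the method of Weinstein \cite{Wei}.

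\emph{2. Comparison with NLS.}
For NLS, a Galilean boost turns a traveling wave into a standing wave. In the mass-critical case all boosts of the ground state have the same mass and are unstable. For \eqref{HW}, the speed changes the mass, and the conserved momentum then fixes the scale. This is why the waves with $v\neq0$ are stable although the equation is mass-critical.

\emph{3. What is not covered.}
We do not classify solutions of higher Morse index, and we do not address asymptotic stability. When $p$ is not an odd integer, we do not prove that ground states are symmetric. Uniqueness at $v=0$ is taken from \cite{FL,FLS}.

\subsection{Strategy of the proof}
Let $Q$ be a symmetric solution of Morse index one, and put $\psi=|Q|^{p-1}Q$. The linearized operator $L$ is nonnegative on $\psi^\perp$.

\textbf{1. Division by a zero.}
If $L\zeta=0$ and $\zeta(x_0)=0$, then $k=\zeta/(x-x_0)$ satisfies
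\[
 (Lk,k)_r=-\frac\pi2(1-v^2)|\nabla\zeta(x_0)|^2 .
\]
It follows that $k$ is never orthogonal to $\psi$. The same formula shows that $Q$ has no zeros, and a version with two zeros shows that $|Q|$ is decreasing in $|x|$.

\textbf{2. A Jacobian on the boundary.}
Suppose $g$ is an extra kernel element, and set $f=\Re(\ol\psi g)$ and $e=\Re(\ol\psi\nabla Q)$. If a combination of $f$ and $e$ vanishes at a point, adding a multiple of $iQ$ gives a kernel element vanishing there. By the first step, the Hilbert transform of that combination is nonzero at this point. Equivalently, the harmonic extensions of the primitives of $f$ and $e$ have a nonvanishing Jacobian on $\R$.

\textbf{3. The contradiction.}
The Jacobian keeps its sign in the upper half-plane. Integrating along level curves shows that $\int_0^xf$ has constant sign for $x>0$. This is incompatible with the relations $g\perp\psi$ and $g\perp Q$.

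\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Notations.}
We write $\nabla=\partial_x$, $\widehat f(\xi)=\int e^{-ix\xi}f\,dx$ and $(f,g)_r=\Re\int f\ol g$. Spaces of complex-valued functions are viewed as real vector spaces. Set $(\Theta f)(x)=\ol{f(-x)}$, so that $f$ is symmetric when $\Theta f=f$.

The symbol of $D_v$ is $m(\xi)=|\xi|-v\xi\ge(1-|v|)|\xi|$. Let $f_\pm$ be the parts of $f$ with frequencies $\pm\xi>0$. Let $S$ be the multiplier with symbol $m'$, that is,
\[
 Sf=(1-v)f_+-(1+v)f_- .
\]

\vspace{5bp}
\noindent\textbf{Function spaces.}
If $h\in H^1$, then $\widehat h\in L^1$. Hence $h_+$ is the boundary value of the holomorphic function
\[
 h_+(z)=\frac1{2\pi i}\int\frac{h(x)}{x-z}\,dx,\qquad\Im z>0,
\]
which is continuous on the closed half-plane and tends to $0$ at infinity. On the boundary,
\begin{equation}\label{plemelj}
 \mathrm{p.v.}\!\int\frac{h(x)}{x-x_0}\,dx=i\pi\bigl(h_+(x_0)-h_-(x_0)\bigr).
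\end{equation}
If $h$ is real, then $h_-=\ol{h_+}$, and $2\Re h_+(z)$ is the Poisson extension of $h$.

Since $m$ is Lipschitz, taking Fourier transforms gives
\begin{equation}\label{commx}
 D_v(xf)=xD_vf-iSf\qquad\text{if }f,\,xf\in H^1 .
\end{equation}
We also use Calder\'on's estimate \cite{Cal}: $\norm{[D_v,a]}_{L^2\to L^2}\lesssim\norm{\nabla a}_{L^\infty}$ for Lipschitz $a$.

\begin{lemma}\label{lem:reg}
Let $\calW(x)$ be a bounded family of real-linear maps of $\C$ that tends to $0$ as $|x|\to\infty$. Suppose $\zeta\in H^1$ solves $(D_v+1)\zeta=\calW\zeta$. Then $x\zeta\in H^1$. If $\calW$ is locally Lipschitz, then $\zeta\in H^2_{\mathrm{loc}}$.
\end{lemma}

\begin{proof}
For bounded Lipschitz $a$,
\begin{equation}\label{loc}
 (D_v+1)(a\zeta)=\calW a\zeta+[D_v,a]\zeta .
\end{equation}
Take $a=x(1+\delta^2x^2)^{-1/2}$ and pair with $a\zeta$. Since $|\calW|\le\frac12$ outside a compact set,
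\[
 \norm{a\zeta}_{L^2}^2\le\tfrac12\norm{a\zeta}_{L^2}^2+C+C\norm{a\zeta}_{L^2}
\]
uniformly in $\delta$. Thus $a\zeta$ is bounded in $L^2$, and by \eqref{loc} in $H^1$. Let $\delta\to0$.

For the second claim take $a\in C_c^\infty$. The right side of \eqref{loc} is then in $H^1$, because $\nabla[D_v,a]\zeta=[D_v,\nabla a]\zeta+[D_v,a]\nabla\zeta$.
\end{proof}

\noindent\textbf{Cauchy theory.}
By \cite[Appendix D]{KLR}, each $u_0\in H^{1/2}$ with $M(u_0)<M(Q_0)$ generates a unique solution $u\in C(\R;H^{1/2})$ of \eqref{HW}. It conserves $M$, $P$ and $E$.

\vspace{5bp}
\noindent\textbf{Ground state.}
We use the following result.

\begin{theorem}[\cite{FL,FLS}]\label{thm:FL}
Let $p>1$. Up to translation, there is exactly one nonzero nonnegative $Q\in H^{1/2}(\R)$ such that $DQ+Q=Q^p$ and the operator $D+1-pQ^{p-1}$ on real functions has Morse index one. It is positive and can be centered so as to be even.
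\end{theorem}

For general $p$ and $v$, a ground state is a nonzero solution of \eqref{Qeq} that minimizes
\[
 \calJ_v(u)\coloneqq\frac{((D_v+1)u,u)_r}{\norm u_{L^{p+1}}^2}.
\]

\vspace{5bp}
\noindent\textbf{Linearized operator.}
Let $Q\in H^{1/2}\setminus\{0\}$ solve \eqref{Qeq}, and set $\psi=|Q|^{p-1}Q$. By Sobolev embedding $\psi\in L^2$, so $Q\in H^1$. Then $\psi\in H^1$, so $Q\in H^2$. Define
\begin{gather*}
 \calV h=|Q|^{p-1}h+(p-1)|Q|^{p-3}\Re(\ol Qh)Q,\\
 L=D_v+1-\calV,\qquad L^0=D_v+1-|Q|^{p-1},
\end{gather*}
with $\calV=0$ where $Q=0$. Both $L$ and $L^0$ are self-adjoint for $(\cdot,\cdot)_r$, with domain $H^1$ and essential spectrum $[1,\infty)$. The operator $L^0$ is complex-linear, $L\le L^0$, and $L^0Q=0$. The \emph{Morse index} of $Q$ is the largest real dimension of a subspace of $H^1$ on which $(Lh,h)_r$ is negative definite.

We have
\begin{equation}\label{kernel}
 L[iQ]=L[\nabla Q]=0,\qquad L[Q]=-(p-1)\psi,\qquad L\Bigl[x\nabla Q+\frac{Q}{p-1}\Bigr]=-Q .
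\end{equation}
For the last identity, Lemma~\ref{lem:reg} gives $x\nabla Q\in H^1$, and \eqref{commx} gives
\[
 L[x\nabla Q]=-iS\nabla Q=D_vQ=\psi-Q .
\]
The functions $iQ$ and $\nabla Q$ are linearly independent, since $|Q|$ is not constant. Also $(LQ,Q)_r<0$, so the Morse index is at least one.

\begin{lemma}\label{lem:index}
Suppose $Q$ has Morse index one. Then $L^0\ge0$. If $h\in H^1$ satisfies $(h,\psi)_r=0$ and $(Lh,h)_r\le0$, then $Lh=0$.
\end{lemma}

\begin{proof}
If $(L^0h,h)_r<0$, then $L$ is negative definite on $\operatorname{span}_\R\{h,ih\}$, which is impossible.

If $h\perp\psi$, then $(Lh,Q)_r=0$ by \eqref{kernel}. So $(Lh,h)_r<0$ would make $L$ negative definite on the plane spanned by $h$ and $Q$. Hence the form is nonnegative on $\psi^\perp$. If it vanishes at $h\in\psi^\perp$, then $h$ is a minimizer and $Lh=\mu\psi$ for some $\mu\in\R$. Pairing with $Q$ gives $\mu=0$.
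\end{proof}

\section{Reduction of the main theorems to the key proposition}

All three theorems follow from the next statement, which is proved in Section~\ref{sec:key}.

\begin{proposition}[Key proposition]\label{key}
Let $p>1$ and $|v|<1$. Let $Q$ be a nonzero symmetric solution of \eqref{Qeq} with Morse index one. Then:
\begin{enumerate}
\item $Q$ has no zeros;
\item $\nabla|Q|^2<0$ on $(0,\infty)$;
\item $\ker L=\operatorname{span}_\R\{iQ,\nabla Q\}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem~\ref{main3} and Theorem~\ref{main1}}

\begin{proof}[Proof of Theorem~\ref{main3} assuming Proposition~\ref{key}]
\

\textbf{Step 1.} The speed $v=0$. Let $Q\in\calG_0$. Since $L^0\ge0$ and $L^0Q=0$, we have $\norm{|Q|}_{\dot H^{1/2}}\ge\norm Q_{\dot H^{1/2}}$. The formula
\[
 \norm{D^{1/2}f}_{L^2}^2=\frac1{2\pi}\iint\frac{|f(x)-f(y)|^2}{(x-y)^2}\,dx\,dy
\]
then forces $Q$ to have constant phase. So $Q$ is nonnegative and even. On real functions $L=D+1-pQ^{p-1}$, and this operator has Morse index one. Thus $Q$ is the even solution in Theorem~\ref{thm:FL}.

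Conversely, that solution belongs to $\calG_0$. Indeed, on imaginary functions $L=L^0$, and $L^0\ge0$ because it annihilates a positive function. Hence $\calG_0$ has exactly one element.

\textbf{Step 2.} Local branches. On the space of symmetric functions in $H^1$, consider the $C^1$ map
\[
 (v,u)\mapsto u-(D_v+1)^{-1}(|u|^{p-1}u).
\]
At $(v_0,Q)$ with $Q\in\calG_{v_0}$, its derivative in $u$ is $I-(D_{v_0}+1)^{-1}\calV$, a compact perturbation of the identity. It is injective by Proposition~\ref{key}(3), because $\Theta=-I$ on $\operatorname{span}_\R\{iQ,\nabla Q\}$. The implicit function theorem gives a $C^1$ branch of symmetric solutions through $(v_0,Q)$, unique in a neighborhood.

At $v_0$, the first four min-max values of $L$ satisfy $\lambda_1<0=\lambda_2=\lambda_3<\lambda_4$. They vary continuously along the branch, and by \eqref{kernel} the kernel always has dimension at least two. So $\lambda_2=\lambda_3=0$ near $v_0$, and the Morse index remains one. The condition $Q(0)>0$ is open. Hence the branch stays in $\calG_v$.

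\textbf{Step 3.} Global branches. Let $v\mapsto Q_v\in\calG_v$ be a maximal branch, and set
\begin{align*}
 s(v)&=\frac12((D_v+1)Q_v,Q_v)_r-\frac1{p+1}\int|Q_v|^{p+1}\\
 &=\frac{p-1}{2(p+1)}((D_v+1)Q_v,Q_v)_r .
\end{align*}
Differentiating the first expression and using \eqref{Qeq}, we get
\begin{equation}\label{action}
 s'(v)=-\frac12P(Q_v),\qquad\text{so}\qquad|s'(v)|\le\frac{C_p}{1-|v|}\,s(v).
\end{equation}

Suppose the branch has an endpoint $v_*\in(-1,1)$, and let $v_n\to v_*$. By Gr\"onwall's inequality, $Q_{v_n}$ is bounded in $H^{1/2}$. By Proposition~\ref{key}(2), $|Q_{v_n}(x)|^2\lesssim|x|^{-1}$. So a subsequence converges in $L^{2p}$, and then in $H^1$ by the equation.

The limit $Q_*$ is a symmetric solution with speed $v_*$. It is nonzero, since \eqref{Qeq} and Sobolev embedding give
\[
 \norm{Q_{v_n}}_{H^{1/2}}^2\lesssim\norm{Q_{v_n}}_{H^{1/2}}^{p+1}.
\]
Its Morse index is at most one, because negativity on a fixed plane is an open condition. So the index equals one. Finally $Q_*(0)\ge0$, and $Q_*(0)\neq0$ by Proposition~\ref{key}(1). Thus $Q_*\in\calG_{v_*}$, and Step~2 extends the branch past $v_*$. This is a contradiction.

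\textbf{Step 4.} Conclusion. Every element of every $\calG_v$ lies on a branch defined on all of $(-1,1)$. By local uniqueness, two branches that meet coincide. By Step~1 there is exactly one branch. Its properties are given by Proposition~\ref{key}. For odd $p$, Lemma~\ref{lem:sym} shows that ground states exist and belong to $\calG_v$ up to phase and translation.
\end{proof}

Theorem~\ref{main1} is the case $p=3$. Note also that $Q_{-v}=\ol{Q_v}$, by uniqueness.

\subsection{Proof of Theorem~\ref{main2}}
Let $p=3$. Write $M_v=M(Q_v)$ and
\[
 K_v(u)=(D_vu,u)_r=\norm{D^{1/2}u}_{L^2}^2-vP(u).
\]

\textbf{Step 1.} The sharp inequality. For $u_\lambda=\lambda^{1/2}u(\lambda\cdot)$,
\[
 \calJ_v(u_\lambda)=\frac{\lambda K_v(u)+M(u)}{\lambda^{1/2}\norm u_{L^4}^2}\ge\frac{2\sqrt{K_v(u)M(u)}}{\norm u_{L^4}^2},
\]
with equality exactly when $\lambda=M(u)/K_v(u)$. Hence $K_v(Q_v)=M_v$, and then $\norm{Q_v}_{L^4}^4=2M_v$ by \eqref{cubic}. We obtain
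\begin{equation}\label{GN}
 \norm u_{L^4}^4\le\frac2{M_v}K_v(u)M(u).
\end{equation}
By Theorem~\ref{main1}, equality holds only for $u=cQ_v(\lambda(\cdot-y))$ with $c\in\C$.

If $M(u)=M_v$, then \eqref{GN} reads $E(u)-\frac v2P(u)\ge0$. Using this for $\pm v$ proves part~(1).

Now let $v\ne0$. Since $Q_0$ is real, $K_v(Q_0)=K_0(Q_0)=M_0$. If equality held in \eqref{GN} for $u=Q_0$, then $Q_0$ would solve \eqref{cubic} with speed $v$, and $v\nabla Q_0=0$. So the inequality is strict, which means $M_v<M_0$. Next, \eqref{GN} with speed $0$ and $u=Q_v$ gives $K_0(Q_v)\ge M_0>K_v(Q_v)$. Therefore
\begin{equation}\label{signs}
 M_v<M_0,\qquad vP(Q_v)>0 .
\end{equation}

\textbf{Step 2.} Coercivity. Fix $v\neq0$, and write $Q=Q_v$ and $\Lambda Q=\frac12Q+x\nabla Q$. The conserved functional
\[
 H=E-\tfrac v2P+\tfrac12M
\]
satisfies $H'(Q)=0$ and $H''(Q)=L$. By Step~1, $Q$ minimizes $H$ on $\{M=M_v\}$. Hence $L\ge0$ on $Q^\perp$.

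Suppose $h$ is orthogonal to $Q$, $i\nabla Q$, $iQ$ and $\nabla Q$, and that $(Lh,h)_r=0$. Then $Lh$ is a multiple of $Q$. By \eqref{kernel} and Theorem~\ref{main1},
\[
 h=a\Lambda Q+h_0,\qquad a\in\R,\quad h_0\in\operatorname{span}_\R\{iQ,\nabla Q\}.
\]
Since $i\nabla Q$ is symmetric and $\Theta h_0=-h_0$, we have $(h_0,i\nabla Q)_r=0$. Differentiating $P(Q_\lambda)=\lambda P(Q)$ for the rescaled functions $Q_\lambda=\lambda^{1/2}Q(\lambda\cdot)$ gives
\[
 (\Lambda Q,-i\nabla Q)_r=\tfrac12P(Q)\ne0 .
\]
So $a=0$. Then $h=h_0$ is orthogonal to itself, and $h=0$.

The form $(\calV h,h)_r$ is weakly continuous on $H^{1/2}$. The usual compactness argument therefore yields $c,C>0$ such that, for all $h\in H^{1/2}$,
\begin{equation}\label{coercive}
\begin{split}
 (Lh,h)_r\ge c\norm h_{H^{1/2}}^2-C\bigl\{&(h,Q)_r^2+(h,i\nabla Q)_r^2\\
 &+(h,iQ)_r^2+(h,\nabla Q)_r^2\bigr\}.
\end{split}
\end{equation}

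\textbf{Step 3.} Stability. Let $\delta=\norm{u_0-Q}_{H^{1/2}}$ be small. By \eqref{signs}, the solution $u$ is global. Let $d(t)$ be the $H^{1/2}$ distance from $u(t)$ to the orbit of $Q$. While $d(t)$ is small, the implicit function theorem gives a decomposition
\[
 u(t)=e^{i\gamma}(Q+\epsilon)(\cdot-y),\qquad(\epsilon,iQ)_r=(\epsilon,\nabla Q)_r=0,\qquad\norm\epsilon_{H^{1/2}}\sim d(t).
\]
Conservation of $M$, $P$ and $H$ gives
\[
 |(\epsilon,Q)_r|+|(\epsilon,i\nabla Q)_r|\lesssim\delta+d^2,\qquad(L\epsilon,\epsilon)_r\lesssim\delta^2+d^3 .
\]
By \eqref{coercive}, $d^2\lesssim\delta^2+d^3$. Since $d$ is continuous and $d(0)\le\delta$, we conclude that $d(t)\lesssim\delta$ for all $t$. \qed

\section{Proof of the key proposition, Proposition~\ref{key}}\label{sec:key}

Throughout this section, $Q$ is a nonzero symmetric solution of \eqref{Qeq} with Morse index one.

\subsection{Division by a zero}

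\begin{lemma}\label{lem:div}
Let $\calL$ be $L$ or $L^0$. Let $\zeta\in H^1\setminus\{0\}$ satisfy $\calL\zeta=0$. Suppose that $\zeta(x_0)=0$ and that $\zeta$ is $H^2$ near $x_0$. Then $k=\zeta/(x-x_0)$ belongs to $H^1$, and
\begin{gather}
 (x-x_0)\calL k=iSk,\qquad\text{in particular }\calL k\neq0,\label{div1}\\
 (\calL k,k)_r=-\frac\pi2(1-v^2)|k(x_0)|^2\le0 .\label{div2}
\end{gather}
\end{lemma}

\begin{proof}
The formula $k(x)=\int_0^1\nabla\zeta(x_0+\tau(x-x_0))\,d\tau$ and Minkowski's inequality show that $k$ is $H^1$ near $x_0$. So $k\in H^1$. The potential in $\calL$ commutes with multiplication by real functions. Hence \eqref{commx} gives
\[
 0=\calL\zeta=(x-x_0)\calL k-iSk .
\]
Since $S$ is invertible, this proves \eqref{div1}.

The function $Sk$ is continuous and $Sk/(x-x_0)\in L^2$. Therefore $(Sk)(x_0)=0$. Together with $k=k_++k_-$, this gives
\[
 k_\pm(x_0)=\frac{1\pm v}2\,k(x_0).
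\]
Put $F=k_+\ol{k_-}$. This function lies in $H^1$ and has only positive frequencies. Expanding $Sk$ and $\ol k$, we find the pointwise identity
\[
 \Re(iSk\,\ol k)=-(1-v)\Im F-(1+v)\Im F=-2\Im F .
\]
By \eqref{div1} and \eqref{plemelj},
\[
 (\calL k,k)_r=-2\Im\ \mathrm{p.v.}\!\int\frac{F(x)}{x-x_0}\,dx=-2\pi\Re F(x_0).
\]
Finally, $F(x_0)=\frac14(1-v^2)|k(x_0)|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}(1)]
Suppose $Q(x_0)=0$. Apply Lemma~\ref{lem:div} with $\calL=L^0$ and $\zeta=Q\in H^2$. It gives $k$ with $(L^0k,k)_r\le0$ and $L^0k\neq0$. This contradicts $L^0\ge0$.
\end{proof}

Since $Q$ is $C^1$ and has no zeros, $\calV$ is locally Lipschitz. By Lemma~\ref{lem:reg}, Lemma~\ref{lem:div} now applies to every nonzero element of $\ker L$, at each of its zeros. Combining it with Lemma~\ref{lem:index}, we obtain
\begin{equation}\label{nonorth}
 \zeta\in\ker L\setminus\{0\},\quad\zeta(x_0)=0\quad\Longrightarrow\quad\int\frac{\Re(\ol\psi\zeta)}{x-x_0}\,dx\neq0 .
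\end{equation}

\subsection{Monotonicity of the modulus}

\begin{proof}[Proof of Proposition~\ref{key}(2)]
The function $|Q|^2$ is positive and tends to $0$. So it suffices to show that it has no critical point $x_1>0$.

At such a point, $\nabla Q(x_1)=icQ(x_1)$ for some $c\in\R$. Then
\[
 \zeta=\nabla Q-icQ
\]
is a nonzero element of $\ker L$ vanishing at $x_1$. Since $\Theta\zeta=-\zeta$, it also vanishes at $-x_1$. Define
\[
 k_1=\frac\zeta{x-x_1},\qquad k_2=\frac\zeta{x+x_1},\qquad\kappa=\frac\zeta{x^2-x_1^2}=\frac{k_1-k_2}{2x_1}.
\]
These functions are in $H^1$, and $k_1=(x+x_1)\kappa$, $k_2=(x-x_1)\kappa$. In particular $\widehat\kappa\in H^1$. Using \eqref{div1} and $(iS\kappa,\kappa)_r=0$, we compute
\begin{align*}
 (Lk_1,k_2)_r&=(iSk_1,\kappa)_r=(iS(x\kappa),\kappa)_r\\
 &=-\frac1{4\pi}\int m'(\xi)\,\partial_\xi|\widehat\kappa|^2\,d\xi=\frac1{2\pi}|\widehat\kappa(0)|^2\ge0 .
\end{align*}
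With \eqref{div2}, this yields
\[
 4x_1^2(L\kappa,\kappa)_r=(Lk_1,k_1)_r+(Lk_2,k_2)_r-2(Lk_1,k_2)_r\le0 .
\]
On the other hand,
\[
 \Re(\ol\psi\kappa)=\frac{|Q|^{p-1}\nabla|Q|^2}{2(x^2-x_1^2)}
\]
is odd, so $(\kappa,\psi)_r=0$. Lemma~\ref{lem:index} gives $L\kappa=0$.

By \eqref{commx}, it follows that $Lk_1=-iS\kappa$. Inserting this in \eqref{div1}, we get
\[
 xS\kappa+S(x\kappa)=0 .
\]
For $\xi\neq0$ this says $\partial_\xi\widehat\kappa=0$. So $\widehat\kappa$ is constant on each half-line, and $\kappa=0$. This contradicts $\zeta\neq0$.
\end{proof}

\subsection{Nondegeneracy}

\begin{proof}[Proof of Proposition~\ref{key}(3)]
Suppose $g\in\ker L$ is not in $\operatorname{span}_\R\{iQ,\nabla Q\}$. Since $L$ commutes with $\Theta$, we may assume $\Theta g=g$ or $\Theta g=-g$. Set
\[
 \omega=|Q|^{p-1},\qquad\varphi=\Re(\ol Qg),\qquad f=\omega\varphi=\Re(\ol\psi g),\qquad e=\Re(\ol\psi\nabla Q).
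\]
The function $f$ is even if $\Theta g=g$, and odd otherwise. The function $e$ is the derivative of $a\coloneqq|Q|^{p+1}/(p+1)$. It is odd, and negative on $(0,\infty)$ by part~(2).

By Lemma~\ref{lem:reg}, the functions $xg$, $xQ$ and $x\nabla Q$ are in $H^1$. So is $x\psi$, since $\nabla(x\psi)=\psi+\calV x\nabla Q$. As $H^1$ is an algebra,
\begin{equation}\label{decay}
 e,\ f,\ x^2e,\ x^2f\in H^1 .
\end{equation}
The kernel of $L$ is orthogonal to its range, so \eqref{kernel} gives
\begin{equation}\label{orth}
 \int f=0,\qquad\int\varphi=0 .
\end{equation}

\textbf{Step 1.} We claim that
\begin{equation}\label{bdry}
 \Im\bigl(f_+(x_0)\,\ol{e_+(x_0)}\bigr)\neq0\qquad\text{for every }x_0\in\R .
\end{equation}
Otherwise $f_+(x_0)$ and $e_+(x_0)$ are linearly dependent over $\R$. So there is $(\alpha,\beta)\in\R^2\setminus\{0\}$ such that the real function $h=\alpha f+\beta e$ has $h_+(x_0)=0$. By \eqref{plemelj},
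\[
 h(x_0)=0,\qquad\int\frac{h(x)}{x-x_0}\,dx=0 .
\]
Since $Q(x_0)\neq0$, the first relation means that $(\alpha g+\beta\nabla Q)(x_0)=icQ(x_0)$ for some $c\in\R$. Then
\[
 \zeta=\alpha g+\beta\nabla Q-icQ
\]
is a nonzero element of $\ker L$, with $\zeta(x_0)=0$ and $\Re(\ol\psi\zeta)=h$. The second relation contradicts \eqref{nonorth}. This proves \eqref{bdry}.

If $f$ were odd, both $f_+(0)$ and $e_+(0)$ would be purely imaginary, contradicting \eqref{bdry}. Hence $f$ and $\varphi$ are even. Replacing $g$ by $-g$ if necessary, we assume that the quantity in \eqref{bdry} is positive on $\R$.

\textbf{Step 2.} We extend this sign to the upper half-plane. Let $A(x,y)$ be the Poisson extension of $a$, so that
\[
 A_x-iA_y=2e_+(x+iy).
\]
Since $e$ is odd and negative on $(0,\infty)$, its Poisson extension satisfies
\begin{equation}\label{Ax}
 A_x(x,y)<0\qquad\text{for }x>0,\ y\ge0 .
\end{equation}
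On the axis,
\begin{equation}\label{Ay}
 A_y(0,y)=\frac1\pi\int\frac{t\,e(t)}{t^2+y^2}\,dt<0\qquad\text{for }y\ge0 .
\end{equation}
Because $A$ is even in $x$, it follows that $e_+$ has no zeros in the closed upper half-plane.

Next we study the behavior at infinity. For $h\in\{e,f\}$, use \eqref{decay} and the identity
\[
 \frac1{x-z}=-\frac1z-\frac x{z^2}+\frac{x^2}{z^2(x-z)}.
\]
Since $\int h=0$ in both cases, we obtain
\[
 z^2h_+(z)=-\frac1{2\pi i}\int xh+(x^2h)_+(z).
\]
The last term tends to $0$ as $|z|\to\infty$ in the closed half-plane. Moreover $\int xf=0$, while $\int xe=-\int a\ne0$. Hence $f_+/e_+\to0$ at infinity.

The function $\Im(f_+/e_+)$ is thus harmonic in the half-plane, continuous up to the boundary, positive on $\R$, and zero at infinity. By the maximum principle,
\begin{equation}\label{interior}
 \Im\bigl(f_+(z)\,\ol{e_+(z)}\bigr)>0\qquad\text{for }\Im z\ge0 .
\end{equation}

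\textbf{Step 3.} Let $b(x)=\int_0^xf$. We claim that $b<0$ on $(0,\infty)$.

The function $b$ is odd. Since $f$ is even with zero integral, $b(x)=-\int_x^\infty f$, and $b\in H^1$ by \eqref{decay}. Its Poisson extension $B$ satisfies $B(0,y)=0$ and $B_x-iB_y=2f_+$. So \eqref{interior} reads
\begin{equation}\label{jac}
 B_xA_y-B_yA_x>0 .
\end{equation}

Fix $r>0$. By \eqref{Ay}, $A(0,y)$ decreases strictly from $a(0)$ to $0$. So there is a unique $y_r>0$ with $A(0,y_r)=a(r)$. By \eqref{Ax}, for each $y\in[0,y_r]$ there is a unique $X(y)\ge0$ with $A(X(y),y)=a(r)$. The function $X$ is continuous on $[0,y_r]$, and positive and smooth on $(0,y_r)$. It satisfies $X(0)=r$ and $X(y_r)=0$. By \eqref{Ax} and \eqref{jac},
\[
 \frac d{dy}B(X(y),y)=B_y-B_x\frac{A_y}{A_x}=\frac{B_xA_y-B_yA_x}{-A_x}>0 .
\]
Therefore $b(r)=B(r,0)<B(0,y_r)=0$.

\textbf{Step 4.} We reach a contradiction. Since $\varphi=b'/\omega$, integration by parts gives
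\[
 \int_0^R\varphi=\frac{b(R)}{\omega(R)}+\int_0^R\frac{b\,\omega'}{\omega^2}.
\]
As $\omega$ is positive and decreasing,
\[
 \frac{|b(R)|}{\omega(R)}\le\int_R^\infty|\varphi|\longrightarrow0\qquad\text{as }R\to\infty .
\]
On $(0,\infty)$ we have $b<0$ and $\omega'<0$. Hence $\int_0^\infty\varphi>0$. But $\varphi$ is even, so this contradicts \eqref{orth}.
\end{proof}

\appendix

\section{Existence and symmetry of ground states}

The following lemma is essentially known; see \cite{KLR,BGLV} for existence and \cite{LS,BLSS} for the Fourier rearrangement. We include a proof in the form used above.

\begin{lemma}\label{lem:sym}
Let $p=2n-1$ with an integer $n\ge2$, and let $|v|<1$. Ground states exist, and each one has the form $e^{i\gamma}Q(\cdot-y)$ with $Q\in\calG_v$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Existence. Let $u_j$ be a minimizing sequence for $\calJ_v$ with $\norm{u_j}_{L^{p+1}}=1$. It is bounded in $H^{1/2}$. By the vanishing lemma of Lions \cite{Lions}, after translations a subsequence converges weakly and a.e.\ to some $u\ne0$.

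Let $\theta=\norm u_{L^{p+1}}^{p+1}\in(0,1]$. The numerator of $\calJ_v$ splits asymptotically between $u$ and $u_j-u$. So does $\norm{u_j}^{p+1}_{L^{p+1}}$, by the Brezis--Lieb lemma \cite{BL}. Hence
\[
 1\ge\theta^{\frac2{p+1}}+(1-\theta)^{\frac2{p+1}},
\]
which forces $\theta=1$. So $u$ is a minimizer, and a positive multiple of it solves \eqref{Qeq}.

\textbf{Step 2.} Morse index. Let $u$ be a ground state. For $h\perp|u|^{p-1}u$, the second derivative of $\calJ_v(u+\tau h)$ at $\tau=0$ is a positive multiple of $(Lh,h)_r$. So $L\ge0$ on a subspace of codimension one, and the Morse index is one.

\textbf{Step 3.} Symmetry. Define $Q$ by $\widehat Q=|\widehat u|$. The numerators of $\calJ_v(Q)$ and $\calJ_v(u)$ agree. Also $\norm u_{L^{2n}}^{2n}$ is a fixed multiple of $\norm{\widehat u^{\,*n}}_{L^2}^2$, and
\begin{equation}\label{conv}
 |\widehat u^{\,*n}|\le\widehat Q^{\,*n}.
\end{equation}
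By minimality, equality holds in \eqref{conv}, and $Q$ is a ground state as well. It is symmetric and $Q(0)>0$, so $Q\in\calG_v$.

Both $\widehat u$ and $\widehat Q$ are in $L^1\cap L^2$, and the Fourier transform of \eqref{Qeq} shows that they are continuous. The same equation shows that the nonempty open set $O=\{\widehat Q>0\}$ contains $O+O-O$. If $O$ contains an interval, it then contains the concentric interval three times as long. Hence $O=\R$.

So $\chi=\widehat u/|\widehat u|$ is continuous on $\R$. Equality in \eqref{conv} means that $\chi(\xi_1)\cdots\chi(\xi_n)$ depends only on $\xi_1+\dots+\xi_n$. In particular,
\[
 \chi(\xi)\chi(\eta)=\chi(\xi+\eta)\chi(0).
\]
Thus $\chi(\xi)=e^{i\gamma}e^{-iy\xi}$ for some $\gamma,y\in\R$, and $u=e^{i\gamma}Q(\cdot-y)$.
\end{proof}

\end{document}
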